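\documentclass[leqno,12pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sK}{\mathscr K}
\newcommand{\sO}{\mathscr O}
\newcommand{\sU}{\mathscr U}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\La}{\Lambda_{\mathrm{alg}}}
\newcommand{\tL}{\widetilde\Lambda}
\newcommand{\pr}[1]{\langle #1\rangle}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Aut}{Aut}
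\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\rk}{rk}

\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\numberwithin{equation}{section}

\title[Global generation on Kummer type fourfolds]{Ample line bundles on Kummer type fourfolds are globally generated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every ample line bundle on every hyperk\"ahler fourfold of generalized Kummer type is globally generated. In arbitrary dimension, we show that a base point of a primitive polarization of square at least four forces the existence of a special curve class. The proofs use theta divisors on moduli spaces of stable objects on noncommutative abelian surfaces. In the appendix, we construct these categories, following Bayer, Perry, Pertusi and Zhao.
\end{abstract}

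\maketitle

\section{Introduction}

The projective geometry of K3 surfaces starts with a theorem of Mayer \cite{May}: an ample line bundle is globally generated, unless it has degree one on the fibers of an elliptic fibration. To our knowledge, no such statement has been available for any deformation type of hyperk\"ahler varieties of higher dimension. We consider the varieties of $\Kum_n$ type, $n\geq2$, which are the deformations of the generalized Kummer $2n$-fold of an abelian surface. We denote their Beauville-Bogomolov-Fujiki form by $q$.

Rie\ss\ showed that big and nef line bundles on these varieties have no base divisor \cite{Rie1}. Base loci of higher codimension are harder to exclude, and they do occur on fourfolds of $K3^{[2]}$ type \cite{Rie2}. The known results in this direction concern the \emph{general} member of a polarized family, and they are obtained by specializing to a generalized Kummer variety \cite{Deb,Var,Pil}. For example, Agostini, Beri, Giovenzana and R\'ios Ortiz \cite{ABGR} study two line bundles of square two on the Kummer fourfold of a Jacobian. They prove that both are globally generated, and that the two models in $\mathbb P^8$ are related by the Coble cubic. They also ask about complete families, and Giovenzana, Rojas and Song have since described the general member of one of them \cite{GRS}. Our main result holds for every member of every family.

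\begin{ThmA}
Let $X$ be a hyperk\"ahler fourfold of $\Kum_2$ type. Every ample line bundle $H$ on $X$ is globally generated.
\end{ThmA}

There is no assumption on the square of $H$, on its divisibility, or on the Picard group of $X$. In particular, $H$ defines a finite morphism, and the general divisor in $|H|$ is smooth. By Castelnuovo-Mumford regularity, $mH$ gives a projectively normal embedding for all $m\geq5$. One half of the proof works in any dimension, and gives a criterion in the style of Reider's theorem. We embed $H^2(X,\ZZ)$ in $H_2(X,\ZZ)$ by means of $q$.

\begin{ThmB}
Let $H$ be a primitive ample line bundle with $q(H)\geq4$ on a variety $X$ of $\Kum_n$ type. If $H$ has a base point, there is a Hodge class $\beta\in H_2(X,\ZZ)\setminus H^2(X,\ZZ)$ with
\[
(H\cdot\beta)^2-q(H)q(\beta)\leq 1+\frac{n+1}{2}\,q(H).
\]
In particular, if $H$ has divisibility one, then it is globally generated outside an explicit finite union of Heegner divisors of the moduli space, and hence whenever $X$ has Picard rank one.
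\end{ThmB}

Let us describe the method. The points of $X$ are stable objects $E$ in a deformation of the derived category of an abelian surface. This description is due to Bayer, Perry, Pertusi and Zhao, in work announced in \cite{BMS,Pert}. The line bundle $H$ corresponds to a Mukai vector $w$, and it is enough to find, for each $E$, a semistable object $F$ of class $w$ with $\RHom(F,E)=0$. For bundles on curves, such an $F$ exists for a large multiple of the class \cite{Fal}, but not always for the class itself \cite{Ray}.

If there is no such $F$, the spaces $\Ext^1(F,E)$ form a sheaf $\sK$ of positive rank on the moduli space of the objects $F$. The rank and determinant of $\sK$ define a new Mukai vector $g$. We prove a positivity property of $g$ by restricting to a K3 surface inside this moduli space, and this gives Theorem B. For fourfolds, we then map a subobject of $E$ to a stable object of class $g$, and we show that the map splits, against stability. When $q(H)=2$ the moduli space contains no K3 surface, and we use sixteen spherical objects instead.

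In Section \ref{sec:prelim} we fix the framework. In Section \ref{sec:class} we study the class $g$ and prove Theorem B. Theorem A is proved in Section \ref{sec:four} for $q(H)\geq4$ and in Section \ref{sec:two} for $q(H)=2$. Section \ref{sec:further} lists some open questions. Since the work of Bayer, Perry, Pertusi and Zhao was not available to us, Appendix \ref{sec:app} proves the facts about their construction that we use.

\section{Preliminaries}\label{sec:prelim}

We work over $\CC$. We fix a variety $X$ of $\Kum_n$ type and an ample line bundle $H$, which we may assume to be primitive. We write $q(H)=2d$.

\subsection{Noncommutative abelian surfaces}

Let $\cB$ be the derived category of a projective K3 surface, with a symplectic action of $\ZZ/2$. The equivariant category $\cA$ has Serre functor $[2]$ and carries a dual involution $\iota$, see \cite{BO}. We denote by $\Ind\colon\cA\to\cB$ the forgetful functor and by $\Res$ its two-sided adjoint, so that $\Res\circ\Ind=\mathrm{id}\oplus\iota$. The model to keep in mind is $\cA=D^b(A)$ for an abelian surface $A$, with $\iota=(-1)^*$ and $\cB=D^b(\Kum_1(A))$.

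Let $\Lambda=U^{\oplus4}$ carry a Hodge structure of K3 type whose algebraic part $\La$ has two positive directions. For a positive definite plane $\Pi\subseteq\La\otimes\RR$, let $Z$ be the orthogonal projection to $\Pi\cong\CC$. We write
\[
x=Z(x)+\xi_x,\qquad x^2=|Z(x)|^2-|\xi_x|^2 .
\]
We say that $\Pi$ lies on a \emph{wall} for $x$ if $x=x_1+x_2$ in $\La$, with $x_i^2\geq0$ and $Z(x_i)\in\RR_{>0}Z(x)$. The next statement is proved in Appendix \ref{sec:app}.

\begin{Prop}\label{prop:nc}
There are $\cA,\cB,\Lambda$ as above, and orthogonal primitive classes $v,w\in\La$ with $v^2=2n+2$ and $w^2=2d$, with the following properties.
\begin{enumerate}
\item Objects of $\cA$ have classes in $\La$, and $\chi=-\pr{\ ,\ }$. The functor $\Ind$ identifies $\Lambda(2)$ with the invariant part of the Mukai lattice of $\cB$.
\item The positive planes parametrize stability conditions on $\cA$ with central charge $Z$, induced by invariant elements of $\Stab^\dagger(\cB)$. Stable objects have classes with $x^2\geq0$, and they form smooth symplectic spaces of dimension $x^2+2$. Every nonzero $x\in\La$ with $x^2\geq0$ is the class of a semistable object.
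\item An abelian fourfold $J$ acts on $\cA$, preserving classes and stability. For two objects $G,G'$, the Chern character of the twisted complex $j\mapsto\RHom(G,jG')$ is given by the same bilinear formula as for $A\times\widehat A$ acting on $D^b(A)$.
\item If $T\in\La$ is primitive and isotropic, the stable objects $T_x$ of class $T$ are the points of an abelian surface $A$, and $\cA\cong D^b(A,\alpha)$ for a Brauer class $\alpha$.
\item Let $x\in\{v,w\}$, and let $\Pi\ni x$ be a rational plane on no wall for $x$. The moduli space $M$ of stable objects of class $x$ is projective. The orbits of $J$ are symplectic, and $J$ permutes transitively the Albanese fibers $Y\subseteq M$. These are points if $x^2=2$. If $x^2\geq4$ they are hyperk\"ahler, and the following holds, where $\sF$ is the twisted universal object.
\begin{enumerate}
\item The rule $\lambda([G])=c_1(\RHom(\sF,G))|_Y$ defines an injective homomorphism on $\La$. If a sheaf of rank $h$ on $M$ has the same twist as $\RHom(\sF,G)$, then its first Chern class on $Y$ is $-\lambda(g)$ for some $g\in\La$ with $\pr{g,x}=h$.
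\item On $x^\perp$, the map $\lambda$ is an isometry up to a positive factor, and it sends the suitably oriented generator of $\Pi\cap x^\perp$ to an ample class.
\item One fiber $Y$ contains a K3 surface $S$ which is a component of the fixed locus of $\iota$. There is an equivalence $\cB\cong D^b(S,\alpha)$ for which the point sheaves are stable, and $\Ind G$ corresponds to $\RHom(\sF,G)|_S[2]$.
\end{enumerate}
\item The plane spanned by $v,w$ lies on no wall for $v$. The corresponding Albanese fiber is $X$, and $H=\pm\lambda(w)$.
\item Let $T\in\Lambda$ be isotropic with $\pr{T,w}=1$. Then $(\cA,\cB,J)$ deforms to $(D^b(A),D^b(\Kum_1(A)),A\times\widehat A)$ in such a way that $w$ becomes $(1,0,-d)$ and $T$ becomes congruent to the class of a point modulo $2$.
\end{enumerate}
\end{Prop}

First Chern classes of twisted sheaves are taken on the moduli stack. The opposite category $\cA^{\mathrm{op}}$ has the same properties.

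\subsection{Rank and degree}

For $x\in\La$ we set
\[
\deg x=\pr{x,v},\qquad\rk x=\pr{x,w},\qquad x_\perp=x-\frac{\rk x}{w^2}\,w .
\]
Let $\cC$ be the component of the positive cone of $w^\perp\subseteq\La\otimes\RR$ that contains $v$. After choosing the sign of $w$, each $\omega\in\cC$ gives a stability condition $\sigma_\omega=(Z_\omega,\cP_\omega)$ with
\[
Z_\omega(x)=-\frac{\rk x}{|w|}+i\,\frac{\pr{x,\omega}}{|\omega|}.
\]
The real part does not depend on $\omega$, hence neither does the heart $\cP_\omega(-\frac12,\frac12]$. Unless we say otherwise, stability refers to $\sigma_v=(Z,\cP)$, and subobjects are taken in $\cP(0,1]$. The \emph{stable factors} of an object are the Jordan-H\"older factors of its Harder-Narasimhan factors.

A point of $X$ is a stable object $E$ of class $v$ and phase $\frac12$. If $F$ is semistable of class $w$ and phase $1$, then $\RHom(F,E)$ lives in degrees $1,2$ and has Euler characteristic zero. Its determinant is a section of $H^{\pm1}$ on $X$. Since $H^{-1}$ has no sections, we get:
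\begin{equation}\label{eq:theta}
\text{if $\RHom(F,E)=0$ for one such $F$, then $E$ is not a base point of $H$.}
\end{equation}
When $n=2$, a class $x$ with $x^2\geq0$ and $\deg x\leq3$ also has $(v-x)^2\geq0$. Thus Proposition \ref{prop:nc}(6) gives:
\begin{equation}\label{eq:ample}
\text{if $n=2$, there is no $x\in\La$ with $x^2\geq0$, $\rk x=0$ and $1\leq\deg x\leq3$.}
\end{equation}

\subsection{Walls}\label{sec:walls}

The walls for $w$ cut $\cC$ into chambers, and we write $M_\omega$ for the moduli space of class $w$ in the chamber of $\omega$. Let $d\geq2$. We use the classification of walls in \cite{Yos16,MYY1,MYY2}. It rests on the dimension count for Harder-Narasimhan strata, which only needs Proposition \ref{prop:nc}(2). In the first two cases below, Proposition \ref{prop:nc}(4) takes us to a twisted abelian surface with $T_x=\sO_x[-1]$.
\begin{itemize}
\item \emph{Hilbert-Chow walls} are the walls $T^\perp$ with $T$ isotropic of rank $1$. Where $\pr{T,\omega}>0$, the space $M_\omega$ parametrizes the sheaves $I_W\otimes P$, with $W$ of length $d$ and $P$ a line bundle of class $w-dT$. On the other side it parametrizes the derived duals of such sheaves.
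\item \emph{Uhlenbeck walls} are the remaining walls $T^\perp$ with $T$ isotropic of rank $2$. Where $\pr{T,\omega}>0$, the space $M_\omega$ parametrizes Gieseker stable twisted sheaves $F$ of rank two, which are locally free off a divisor of $M_\omega$. On the other side it parametrizes the complexes $R\mathcal Hom(F,\det F)$.
\item Across any other wall, $M_\omega$ and its universal object do not change in codimension one.
\end{itemize}

\subsection{Isotropic classes}

The following bound is a variant of the estimates by Harder-Narasimhan polygons in \cite{FL,LR}.

\begin{Lem}\label{lem:clifford}
Fix any positive plane. Let $T$ be primitive and isotropic, and let $G$ be a stable object of class $u$ whose phase exceeds that of $T_x$ by $\theta/\pi$, with $0<\theta\leq\pi/2$. For general $x$,
\[
\dim\Hom(T_x,G)\leq|Z(u)|\,|Z(T)|\,(1-\cos\theta).
\]
If $\xi_u=0$, the right hand side can be divided by two.
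\end{Lem}

\begin{proof}
Consider the objects $T_x[1]$ as point sheaves. Then $G$ lies in the tilted heart \cite[\S10]{Bri}, \cite{HMS}, with a subobject $\mathcal H^{-1}(G)[1]$ and a quotient $\mathcal H^0(G)$, of classes $u_1,u_2$. The dimension $\rho$ in the statement is the generic rank of the sheaf $\mathcal H^{-1}(G)$. Hence $\pr{u_1,T}=-\rho$ and $\pr{u_2,T}=\rho+\pr{u,T}$.

For a class $y$ such that $Z(y)$ makes an angle $\vartheta$ with $Z(T)$, set $s(y)=|Z(y)||Z(T)|\sin\vartheta$. This is linear in $y$. If $y$ is the class of a stable object, then $|\xi_y|\leq|Z(y)|$, so the Cauchy-Schwarz inequality gives
\[
\pm\pr{y,T}\leq|Z(y)||Z(T)|(1\pm\cos\vartheta).
\]
The stable factors of the subobject have $\vartheta\leq\theta$, and those of the quotient have $\vartheta\geq\theta$. With $t=\tan(\theta/2)$ we obtain $\rho/t\leq s(u_1)$ and $t(\rho+\pr{u,T})\leq s(u_2)$. The first inequality gives $\rho\leq t\,s(u)$, which is the stated bound. If $\xi_u=0$, then $\pr{u,T}=|Z(u)||Z(T)|\cos\theta$, and the sum of the two inequalities gives half of the bound.
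\end{proof}

\begin{Lem}\label{lem:caseA}
If $\La$ contains an isotropic class $T$ of rank $1$ and degree $0$, then $H$ is globally generated.
\end{Lem}

\begin{proof}
The classes $T$ and $o=w-dT$ are a standard basis of a hyperbolic plane in $v^\perp$. Suppose that the plane spanned by $v$ and $ao+bT$, with $a,b>0$, lies on a wall $v=x_1+x_2$. Then $\pr{x_i,o}\pr{x_i,T}\leq0$, so projecting $x_i$ to $\{o,T\}^\perp$ does not decrease its square. The projections contradict Proposition \ref{prop:nc}(6). Hence every $E\in X$ is stable for all these planes.

Now $|Z(T)|^2=a/2b$ can be made arbitrarily small, so Lemma \ref{lem:clifford} gives $\Ext^1(T_x,E)=0$, and thus $\RHom(T_x,E)=0$, for general $x$. In the same way $\RHom(P,E)=0$ for a general stable $P$ of class $o$. We apply \eqref{eq:theta} to $F=P\oplus T_x^{\oplus d}$.
\end{proof}

\emph{From now on we assume that there is no such class.} A class of degree $0$ and rank $1$ has square at most $1/w^2$. Hence every stable object of phase $1$ has rank at least $2$.

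\section{The class of a base point}\label{sec:class}

In this section and in the next one we assume $d\geq2$. Let $\omega$ lie in a chamber, and let $G$ be an object all of whose $\sigma_\omega$-phases are less than $1$. On $M_\omega$ we have
\[
\Psi(G):=\RHom(\sF,G)\cong[V^1\to V^2\to\cdots]
\]
for some twisted vector bundles $V^i$. We set $\sK_\omega(G)=\ker(V^1\to V^2)$. This is a reflexive sheaf, whose fiber at a general $F$ is $\Ext^1(F,G)$. By the \emph{class} of a subsheaf $\sU\subseteq\sK_\omega(G)$ we mean the vector $g$ with $c_1(\sU)|_Y=-\lambda(g)$. Note that $\rk g$ is the rank of $\sU$. We denote the class of $\sK_\omega(G)$ itself by $g_\omega(G)$.

\subsection{Restriction to a K3 surface}

\begin{Lem}\label{lem:neg}
The class $g$ of a nonzero subsheaf $\sU\subseteq\sK_\omega(G)$ satisfies $\pr{g,\omega}>0$.
\end{Lem}

\begin{proof}
The hypothesis on $G$ is open in $\omega$, so we may take $\omega$ rational. We restrict to a general Albanese fiber $Y$. After translating $G$ by $J$, we may assume that $Y$ contains the K3 surface $S$. Set $K=\ker(V^1|_S\to V^2|_S)=\mathcal H^{-1}(\Ind G)$.

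The point sheaves of $S$ are stable of phase $1$. By \cite[\S10]{Bri} and \cite{HMS}, the heart of $\sigma_\omega$ is the tilt of $\operatorname{Coh}(S,\alpha)$ at slope zero. Slopes are taken for the polarization $\lambda(\omega)|_S$, and they are normalized so that $\lambda(x)|_S$ has degree $2\pr{x,\omega}$. A $\mu$-stable subsheaf $K'\subseteq K$ of nonnegative slope would give a nonzero map $K'[1]\to\Ind G$ from an object with phases at least $1$. Hence $\mu_{\max}(K)<0$.

Let $h$ be the rank of $\sU$, and let $N$ be the normal bundle of $S$ in $Y$. The map $\det\sU\to\bigwedge^hV^1$ vanishes to some order $m\geq0$ along $S$. Its composition with the natural map $\bigwedge^hV^1\to\bigwedge^{h-1}V^1\otimes V^2$ is zero. Therefore its leading term is a nonzero map
\[
\det\sU|_S\longrightarrow\big(\textstyle\bigwedge^hK\big)^{\vee\vee}\otimes\operatorname{Sym}^mN^\vee .
\]
The involution $\iota$ preserves the symplectic form and the Ricci-flat metric in the class $\lambda(\omega)$. So $S$ is a totally geodesic hyperk\"ahler submanifold, and the curvature of $N$ is of type $(1,1)$ for all the complex structures. It follows that $N$ is polystable of degree zero \cite{Ver}. The target of the map above thus has negative maximal slope, and $-2\pr{g,\omega}<0$.
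\end{proof}

\subsection{Crossing the walls}

Let $T^\perp$ be a Hilbert-Chow or an Uhlenbeck wall, with $\rk T>0$, and let $M_\omega$ be an adjacent moduli space of sheaves. Assume that the phases of $G$ are less than $1$ on the wall, so that $\Hom(T_x,G)=0$. A general point of the exceptional divisor $D\subseteq M_\omega$ has the form $F=\ker(F'\to\sO_x)$. It moves in the line $\ell$ of all quotients $F'\to\sO_x$, over which we have a triangle
\begin{equation}\label{eq:line}
T_x\boxtimes\sO(1)\longrightarrow\sF|_\ell\longrightarrow F'\boxtimes\sO .
\end{equation}
In particular $\lambda(y)\cdot\ell=\pr{y,T}$ for all $y$. At the point $F$, the sheaf $\sK_\omega(G)$ is a subbundle of $V^1$, so its fiber is a subspace of $\Ext^1(F,G)$. Let $r$ be the dimension of the image of this subspace in $\Ext^1(T_x,G)$. By \eqref{eq:line}, the kernel of $V^1|_\ell\to V^2|_\ell$ is an extension of a subsheaf of $\Ext^1(T_x,G)\otimes\sO(-1)$ by $\Ext^1(F',G)\otimes\sO$. Hence $\det\sK_\omega(G)$ has degree at most $-r$ on $\ell$, that is,
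\begin{equation}\label{eq:nef}
\pr{g_\omega(G),T}\geq r .
\end{equation}

\begin{Lem}\label{lem:cross}
Let $\omega_1,\omega_2$ lie on the two sides of a general point of a wall which is not a Hilbert-Chow wall. Assume that the phases of $G$ at this point are less than $1$. Then the linear form $g_{\omega_2}(G)-g_{\omega_1}(G)$ is zero on the wall and nonpositive at $\omega_2$.
\end{Lem}

\begin{proof}
The two classes are equal unless we have an Uhlenbeck wall $T^\perp$. The statement is symmetric, so we may assume $\pr{T,\omega_1}>0$. Write $g_i,\sK_i,\lambda_i,\sF_i$ for the data on the two sides, and identify the moduli spaces by $\sF_2=R\mathcal Hom(\sF_1,\det\sF_1)$. In codimension one on the moduli space, there is a triangle
\[
\mathscr N[-2]\longrightarrow\sF_1\longrightarrow\sF_2,
\]
where $\mathscr N$ is the family of sheaves $\sO_x$ parametrized by $D$, up to a line bundle \cite{MYY1}. Over a point of $D$, the first map is adjoint to an element of the one-dimensional space $\Hom(T_x,F)$. Applying $\RHom(-,G)$, we see that $\sK_2\subseteq\sK_1$ has colength $r'\leq r$ along $D$. The triangle also gives $\lambda_2(y)=\lambda_1(y)+\pr{y,T}D$ for all $y$.

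On $Y$ we have $D=\lambda_1(\delta)$, where $\delta$ is a positive multiple of $T_\perp$. Since $D\cdot\ell=-2$, we get $\lambda_2(\delta)=-D$. Comparing the determinants of $\sK_1$ and $\sK_2$ gives
\[
g_2=g_1+(\pr{g_1,T}-r')\,\delta,
\]
and we conclude by \eqref{eq:nef}.
\end{proof}

If $T,T'$ are isotropic of rank $\pm1$, then $T_\perp^2=-1/w^2$ and $|\pr{T_\perp,T'_\perp}|\geq1/w^2$. So distinct Hilbert-Chow walls are disjoint in $\cC$. None of them contains $v$. Let $\cD$ be the component of their complement that contains $v$.

We fix a chamber with $v$ in its closure, and we write $M$, $\sK(G)$, $g(G)$ for the data in this chamber. All objects of $M$ are $\sigma_v$-semistable. The general one is stable in every chamber around $v$, hence it is $\sigma_v$-stable. For $G\in\cP(0,1)$, let $\sK'(G)$ be the dual of $\mathcal H^2\Psi(G)$. Its general fiber is $\Hom(G,F)$, and the ranks of $\sK(G)$ and $\sK'(G)$ differ by $\rk G$. Passing to $\cA^{\mathrm{op}}$, with $F[-1]$ in place of $F$, exchanges $\sK$ and $\sK'$. It preserves degrees and changes the sign of ranks. We call $G$ \emph{good} if $\sK(G)=0$ or $\sK'(G)=0$.

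\begin{Prop}\label{prop:pos}
Let $G\in\cP(0,1)$ with $\sK(G)\neq0$, and set $g=g(G)$.
\begin{enumerate}
\item We have $\deg g\geq1$. If $G\in\cP(0,\frac12]$, then $g$ is positive on $\cD$.
\item If $G$ is not good, and $c_1(\sK'(G))|_Y=-\lambda(g')$, then $\deg g'\geq1$ and $\deg g+\deg g'\leq\deg G$.
\item Let $G\in\cP(0,\frac12]$, and assume $g_\perp\notin\overline\cC$. Then $\pr{g_\perp,T}<0$ for an isotropic class $T$ with $\rk T=\pm1$ and $\deg T>0$, such that $T^\perp$ bounds $\cD$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) Let $\Omega\subseteq\cD$ be a convex neighborhood of $v$ on which the phases of $G$ are less than $1$. If $G\in\cP(0,\frac12]$, we can take $\Omega=\cD$. Join our chamber to a general $\omega\in\Omega$ by a general segment. Lemmas \ref{lem:cross} and \ref{lem:neg} give $\pr{g,\omega}\geq\pr{g_\omega(G),\omega}>0$. As $\Omega$ is open, $g$ is positive on all of it.

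(2) The first claim is (1) for $\cA^{\mathrm{op}}$. The class $\lambda([G]-g-g')$ is that of the divisorial torsion of $\mathcal H^2\Psi(G)$. It is effective, so it pairs nonnegatively with the nef class $\lambda(v)$.

(3) Since $\deg g>0$, we have $g_\perp^2<0$. The ray $v+tg_\perp$, $t\geq0$, reaches the hyperplane $g^\perp$ inside $\cC$. By (1) it has left $\cD$ at that point, and the wall that it meets first is the required one.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $E$ be a base point. By \eqref{eq:theta}, it is not good. By Proposition \ref{prop:pos}(2), and after passing to $\cA^{\mathrm{op}}$ if necessary, $g=g(E)$ satisfies $1\leq\deg g\leq n+1$. If $g_\perp\in\overline\cC$, set $x=g$.

Otherwise, take $T$ as in Proposition \ref{prop:pos}(3), and write $g_\perp=p+cT_\perp$ with $p\perp T$. The coefficient $c=-w^2\pr{g_\perp,T}$ is a positive integer. The whole wall $T^\perp$ lies in $\overline\cD$, so $p$ is nonnegative on it, and $p\in\overline\cC$. Hence $\deg T\leq\deg g$, and we set $x=T$.

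In both cases $k=\deg x$ satisfies $1\leq k\leq n+1$, and $x_\perp^2\geq-1/w^2$. The projection $\beta=x-\frac{k}{2n+2}v$ lies in $H_2(X,\ZZ)\setminus H^2(X,\ZZ)$, and
\[
(H\cdot\beta)^2-q(H)q(\beta)=w^2\Big(\frac{k^2}{2n+2}-x_\perp^2\Big)\leq1+\frac{n+1}2\,q(H).
\]
If $H$ has divisibility one, it is primitive in $H_2(X,\ZZ)$. Then $\beta$ is not proportional to $H$, and the two classes span a rank two lattice of bounded discriminant.
\end{proof}

\subsection{Hilbert-Chow walls for fourfolds}

From now on $n=2$, so that $v^2=6$.

\begin{Prop}\label{prop:cone}
Let $G$ be a subobject of a point $E\in X$, or a stable object of degree $2$ and negative rank. Then $g(G)_\perp\in\overline\cC$.
\end{Prop}

\begin{proof}
We start with a vanishing. Let $L$ be a primitive isotropic class of degree $k>0$ and rank $-a<0$, with $6a^2/w^2<4k+4$. We claim that
\begin{equation}\label{eq:van}
\Hom(L_x,G)=0\quad\text{for a general stable object $L_x\in\cP(0,\tfrac12)$ of class $L$.}
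\end{equation}
Indeed, let $f(z)=|z||Z(L)|-z\cdot Z(L)$. Then $f(Z(v))=\sqrt{k^2+6a^2/w^2}-k<2$. So the second bound of Lemma \ref{lem:clifford} proves the claim for $E$, and hence for its subobjects. If $G$ is stable of degree $2$, we may assume that its phase is larger than that of $L_x$. Then $3Z(G)$ lies on the horizontal segment from $Z(v)$ to the ray of $Z(L)$. As $f$ is convex and vanishes on this ray, $f(Z(G))<\frac23$, and the first bound applies.

Let $T$ be isotropic with $\rk T=\pm1$ and $\deg T>0$, such that $T^\perp$ bounds $\cD$. By Proposition \ref{prop:pos}(3), we have to show that $\pr{g(G),T_\perp}\geq0$. Move from a general point of our chamber in the direction $T_\perp$, up to a point $\omega$ just before the wall. By Lemma \ref{lem:cross}, the class $g=g_\omega(G)$ satisfies $\pr{g(G),T_\perp}\geq\pr{g,T_\perp}$. With $h=\rk g$, we have
\[
\pr{g,T_\perp}=\pr{g,T}-\frac{h\rk T}{2d}.
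\]

Assume $\rk T=1$, so that $F=I_W\otimes P$. The object $P[-1]$ is isotropic of rank $-d$ and degree $d\deg T$. So \eqref{eq:van} gives $\Ext^1(P,G)=0$, and for general $F$ we get
\[
\Ext^1(F,G)\hookrightarrow\bigoplus_{x\in W}\Ext^1(T_x,G).
\]
By symmetry the $d$ projections have the same rank, which is then at least $h/d$. Their kernels are the spaces $\Ext^1(F',G)$ with $F'=I_{W\setminus x}\otimes P$. So these have dimension at most $h-h/d$ for general $F'$. In \eqref{eq:nef} we thus have $r\geq h/d$, and $\pr{g,T_\perp}\geq0$.

Assume $\rk T=-1$. The dual of \eqref{eq:line} is a triangle $F'\boxtimes\sO\to\sF|_\ell\to T_x[1]\boxtimes\sO(-1)$ with $T_x\in\cP(0,\frac12)$, and again $\lambda(y)\cdot\ell=\pr{y,T}$. By \eqref{eq:van}, the kernel of $V^1|_\ell\to V^2|_\ell$ embeds in $\Ext^1(F',G)\otimes\sO$. Hence $\pr{g,T}\geq0$, and we are done.
\end{proof}

\section{Polarizations of square at least four}\label{sec:four}

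We call $g\in\La$ \emph{admissible} if $\rk g>0$, $1\leq\deg g\leq3$ and $g_\perp\in\overline\cC$.

\begin{Lem}\label{lem:num}
Let $g$ be admissible, and let $u$ be the class of a stable object in $\cP(0,1]$.
\begin{enumerate}
\item We have $g^2\geq2$ and $\rk g\geq2$.
\item If $\rk u>0$, then $\pr{u,g}\geq1$. If $\rk u\leq0$, then $\pr{u,g}\leq\frac13\deg u\deg g$.
\end{enumerate}
\end{Lem}

\begin{proof}
Write $Z(y)=-a_y+ib_y$. We have $g^2=a_g^2+g_\perp^2>0$, so $g^2\geq2$. Also $0\leq g_\perp^2=b_g^2-|\xi_g|^2$ and $b_g^2\leq\frac32$. This gives $|\xi_g|\leq b_g$ and $a_g^2\geq|\xi_g|^2+\frac12$. In particular $(\rk g)^2\geq d\geq2$. For (2), we combine these bounds with $|\pr{u,g}-a_ua_g-b_ub_g|\leq(|a_u|+b_u)|\xi_g|$.
\end{proof}

\subsection{Existence of maps}

\begin{Lem}\label{lem:maps}
Let $E_0\in\cP(0,\frac12]$ and $G\in\cP(\frac12,1)$ be nonzero, of classes $e,g$, with $g^2>0$. Set $\kappa=\pr{e,g}$ and $m=e^2g^2/4$. Assume that
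\begin{equation}\label{eq:kappa}
\kappa\leq1,\qquad\text{or}\qquad\kappa=2\text{ and }m\geq1,\qquad\text{or}\qquad\kappa=3\text{ and }m\geq2.
\end{equation}
Then $\Hom(E_0,jG)\neq0$ for some $j\in J$.
\end{Lem}

\begin{proof}
The complex $\RHom(E_0,jG)$ lives in degrees $0,1$. If the statement fails, then $V=\RHom(E_0,jG)[1]$ is a twisted vector bundle of rank $\kappa\geq0$ on $J$. So its Chern classes $c_i$ vanish for $i>\kappa$, also after a formal twist by a line bundle.

We compute them on $J=A\times\widehat A$. Let $\mathscr P$ be the Poincar\'e bundle and $\pi=c_1(\mathscr P)$. The bilinear map $(e,g)\mapsto\operatorname{ch}(V)\exp(-\pi/2)$ is equivariant for $\operatorname{Spin}(8,\CC)$, which acts on $H^*(J,\CC)$ by ring automorphisms and on $\Lambda_\CC$ through $\operatorname{SO}(\Lambda_\CC)$; see \cite{Orl} and \cite[\S6.1]{Mar25}. By Witt's theorem, a pair that spans a nondegenerate plane is conjugate to $e=e_1[\sO]-e_2[\sO_0]$, $g=g_1[\sO]-g_2[\sO_0]$. For such a pair,
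\[
[V]=e_1g_2[\mathscr P]+e_2g_1[\sO]-e_1g_1[\sO_{A\times0}]-e_2g_2[\sO_{0\times\widehat A}].
\]
Let $\eta,\eta'$ be the classes of the two surfaces, and let $a=e_1g_2$, so that $a(\kappa-a)=m$. Then
\[
c(V)=(1+\pi)^a(1+e_1g_1\eta)(1+e_2g_2\eta'),\qquad\pi^4=24,\quad\pi\eta=\pi\eta'=0,\quad\eta\eta'=1 .
\]
For $\kappa=3$ we find $c_4=a(a-1)(a-2)(a-3)+m=m(m-1)$. For $\kappa=2$, the twist of $V$ by $-\pi/2$ has fourth Chern class $c_4+\frac12c_3\pi=m^2$. By continuity, these two formulas hold for all pairs. For $\kappa=1$ the plane is nondegenerate, and $c_2=\binom a2\pi^2+e_1g_1\eta+e_2g_2\eta'\neq0$ because $g_1g_2\neq0$. For $\kappa=0$, the class $c_1$ is the image of $e\wedge g$ under a nonzero equivariant map $\bigwedge^2\Lambda_\CC\to H^2(J,\CC)$. This map is injective because the source is irreducible, and $e\wedge g\neq0$ because the phases differ. Each case gives a contradiction.
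\end{proof}

\subsection{Jumping loci}

\begin{Lem}\label{lem:jump}
Let $g$ be admissible. Assume that no semistable object of class $g$ has a stable subobject of positive rank and smaller degree. Then, for a general such object $G$, the locus $\{F\in M\mid\Hom(G,F)\neq0\}$ has codimension at least $3$.
\end{Lem}

\begin{proof}
By assumption, all semistable objects of class $g$ are stable. Let $M(g)$ be their moduli space. If the statement fails, there is a subvariety $W\subseteq M(g)\times M$ of codimension at most $2$ whose points carry a nonzero map $\varphi\colon G\to F$. The difference of the two symplectic forms has rank at least $g^2+w^2$ on $W$.

After a generically finite base change and after shrinking $W$, the maps $\varphi$ and the stable factors of $\ker\varphi$ and $\operatorname{coker}\varphi$ form families. Let $c_i$ be the classes of these factors. Mukai's two-form is the trace of the square of the Kodaira-Spencer class, so it is additive in exact triangles. Our form is therefore a signed sum of pullbacks from the moduli spaces of the $c_i$, and
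\begin{equation}\label{eq:rank}
\sum_i(c_i^2+2)\geq g^2+w^2 .
\end{equation}

We bound the left hand side. A class $c$ of degree $k$ and rank $\pm a$ has $c^2\leq a^2/w^2+k^2/6$. Since $w^2\geq4$ and $c^2$ is even, this gives
\begin{equation}\label{eq:conv}
c^2+2\leq a+k\qquad\text{if}\quad 0\leq k\leq3,\quad1\leq a\leq w^2-2,\quad(k,a)\neq(0,1).
\end{equation}
The image and the cokernel of $\varphi$ have phase $1$, so their stable factors have degree $0$ and rank at least $2$. The factors of $\ker\varphi$ have positive degree, and they have nonzero rank by \eqref{eq:ample}.

Suppose that all factors of $\ker\varphi$ have negative rank. Then $\sum|\rk c_i|=w^2-\rk g\leq w^2-2$, and \eqref{eq:conv} bounds the sum by $w^2-2+\deg g\leq w^2+1$. This contradicts \eqref{eq:rank}.

Otherwise, the first stable factor of $\ker\varphi$ has positive rank. By assumption it has the same degree as $G$, so $\ker\varphi$ is stable. Its class is $g-f$, where $f$ is the class of the image. If $f=w$, the sum is $g^2+w^2+2-2\rk g$, which is too small. If $f\neq w$, we apply \eqref{eq:conv} to $f$ and to the factors of the cokernel. The sum is at most
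\[
(g^2+\rk f-2\pr{g,f})+(w^2-\rk f),
\]
which is again too small by Lemma \ref{lem:num}.
\end{proof}

\subsection{A splitting argument}

\begin{Prop}\label{prop:split}
There is no object $E_0\in\cP(0,\frac12]$ with all of the following properties.
\begin{enumerate}
\item The class $g=g(E_0)$ is admissible, and the pair $[E_0],g$ satisfies \eqref{eq:kappa}.
\item Every subobject $E_1\subseteq E_0$ of smaller degree has $\sK(E_1)=0$.
\item Every stable object in $\cP(0,1)$ of degree less than $\deg g$ is good.
\end{enumerate}
\end{Prop}

\begin{proof}
Suppose that $E_0$ exists. We first note that any nonzero map $E_0\to C$ with $C\in\cP(0,1)$ induces an injection $\sK(E_0)\hookrightarrow\sK(C)$. Indeed, its image $I$ has positive degree, so $\sK(E_0)\to\sK(I)$ is injective by (2). And $\sK(I)\to\sK(C)$ is injective because $\Hom(F,C/I)=0$ for general $F$.

Let $G$ be any semistable object of class $g$. Such objects exist because $g^2>0$. By Lemma \ref{lem:maps}, after translating $G$ by $J$ we have a nonzero map $\varphi\colon E_0\to G$.

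Suppose that $G$ has a stable subobject $C$ of positive rank and smaller degree. We enlarge $C$ by the part of phase $1$ of $G/C$. Then $C$ and $G/C$ both lie in $\cP(\frac12,1)$, and both have degree less than $\deg g$. By (3), the sheaves $\sK(C)$ and $\sK(G/C)$ have ranks $\rk C$ and $\rk G/C$, which are less than $\rk g$. But $E_0$ maps nontrivially to $C$ or to $G/C$, and $\sK(E_0)$ has rank $\rk g$. This is impossible, so Lemma \ref{lem:jump} applies.

We now take $G$ in a general orbit of $J$, and we restrict to a general Albanese fiber $Y$. The sheaf $\mathscr T=\mathcal H^2\Psi(G)$ is supported in codimension at least $3$. So $\sK(G)$ has class $g$, and the injection $\sK(E_0)\to\sK(G)$ is a map of reflexive sheaves with the same rank and determinant. It is therefore an isomorphism on $Y$.

Let $Q$ be the cone of $\varphi$. By what we have just seen, the composition $\sK(G)[-1]\to\Psi(G)\to\Psi(Q)$ is zero. So $\Psi(G)\to\Psi(Q)$ factors through $\mathscr T[-2]$. Now $\Psi(Q)$ is a complex of vector bundles in nonnegative degrees, and $\Ext^i(\mathscr T,V)=0$ for every vector bundle $V$ and every $i\leq2$. Hence $\Psi(G)\to\Psi(Q)$ is zero on $Y$.

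The fiber $Y$ contains a translate of the K3 surface $S$. Since $\Ind$ is faithful, Proposition \ref{prop:nc}(5c) shows that $G\to Q$ is zero. Thus $\varphi$ has a section. But $\Hom(G,E_0)=0$ by comparing phases.
\end{proof}

\begin{proof}[Proof of Theorem A for $d\geq2$]
Stable objects of degree $1$ are good by Proposition \ref{prop:pos}(2). Suppose that a stable object $E_0$ of degree $2$ is not good. By \eqref{eq:ample} and duality, we may assume that it has negative rank. Then $g=g(E_0)$ has degree $1$, it is admissible by Proposition \ref{prop:cone}, and $\pr{[E_0],g}\leq0$ by Lemma \ref{lem:num}. The subobjects of degree $1$ are stable of negative rank, so they have $\sK=0$. This contradicts Proposition \ref{prop:split}. Hence all stable objects of degree $1$ or $2$ are good.

Now let $E$ be a base point of $H$. It is not good, and by duality we may assume $\deg g(E)\leq3$. Choose a subobject $E_0\subseteq E$ of minimal degree with $\sK(E_0)\neq0$. After enlarging it without changing the degree, the quotient $R=E/E_0$ is zero or lies in $\cP(\frac12,1)$. Set $g=g(E_0)$. The sheaf $\sK(E)/\sK(E_0)$ embeds in $\sK(R)$, so $\deg g\leq\deg g(E)\leq3$ by Lemma \ref{lem:neg}. Thus $g$ is admissible by Proposition \ref{prop:cone}. To contradict Proposition \ref{prop:split}, it remains to check \eqref{eq:kappa}.

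If $R=0$, then $\kappa=\deg g\leq3$ and $m=3g^2/2\geq3$. If $R\neq0$, each stable factor of $R$ pairs positively with $g$, so $\kappa=\deg g-\pr{[R],g}\leq2$. In case of equality, $\deg g=3$ and $R$ is stable. Since $E_0$ is not good, Proposition \ref{prop:pos}(2) then gives $\deg E_0\geq4$. Hence $[E_0]^2=6-2\deg R+[R]^2\geq2$, and $m\geq1$.
\end{proof}

\section{Polarizations of square two}\label{sec:two}

Let $d=1$. We work in $\cB$, and we follow the wall-crossing form \cite{Bay} of Lazarsfeld's approach to Brill-Noether theory. A group of symmetries will keep the number of walls small.

\subsection{Sixteen spherical objects}

We first describe the Mukai lattice $\tL$ of a Kummer surface $\Kum_1(A)$, with exceptional curves $N_p$, $p\in A[2]$. The group $\Gamma=A[2]$ acts on it. Let $o=[\sO_A]\in\Lambda$, and let $e\in\tL$ be the difference of the classes of the two linearizations of $\sO_A$. Then $e^2=-8$, $e\perp\Ind\Lambda$, and $[\sO]=\frac12(\Ind o+e)$. The invariant part of $H^2$ is spanned by the image of $H^2(A,\ZZ)$ and by $\frac12\sum N_p$, so
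\[
\tL^\Gamma=\Ind\Lambda+\ZZ[\sO].
\]
Let $w=(1,0,-1)$. The sixteen spherical classes $f_p=[\sO(-N_p)]$ are permuted by $\Gamma$, and they satisfy
\[
\Res f_p=w,\qquad\sum_pf_p=\Ind(8w)+6e .
\]
For $u\in\tL$, let $\bar u$ be its average over $\Gamma$, and set $\nu(u)=\bar u^2-u^2\geq0$.

\begin{Lem}\label{lem:nu}
If $0<\nu(u)<2$, then either $\nu(u)=\frac32$ and the orbit of $u$ has $4$ elements, or $\nu(u)=\frac{15}8$ and it has $16$ elements.
\end{Lem}

\begin{proof}
The projection of $u$ to the span of the $N_p$ lies in the dual of the Kummer lattice. So it has the form $\frac12\sum n_pN_p$, where $p\mapsto n_p\bmod2$ is a polynomial of degree at most two on $A[2]$. We have $2\nu=\sum n_p^2-\frac1{16}(\sum n_p)^2$. After adding a constant to the $n_p$ and changing their sign, we may assume $0\leq\sum n_p\leq8$. The number of odd $n_p$ is $0,4,6$ or at least $8$. So $0<2\nu<4$ only if the nonzero values are $(1^4)$, $(1^3,-1)$, $(2)$ or $(1^6)$. The first is the characteristic function of an affine plane, and it has $\nu=\frac32$. The other three have $\nu=\frac{15}8$ and trivial stabilizer. For the last one, note that a quadratic polynomial which is invariant under a nonzero translation takes the value $1$ at a number of points divisible by four.
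\end{proof}

We go back to our category. The isotropic classes $T\in\Lambda$ with $\pr{T,w}=1$ span $\Lambda/2\Lambda$, they are permuted by $T\mapsto w-T$, and $\La$ has rank at most $6$. So we can choose $T$ such that $w-T$ is not congruent modulo $2$ to an algebraic class. We transport the structure above along the deformation of Proposition \ref{prop:nc}(7). Then $o$ is not algebraic modulo $2$, so every $\Gamma$-invariant algebraic class has the form
\begin{equation}\label{eq:inv}
\Ind a+te,\qquad a\in\La,\ t\in\ZZ,\qquad\text{with square }2a^2-8t^2\in4\ZZ .
\end{equation}
The elements of $\Gamma\subseteq J[2]$ commute with $\iota$. So they act on $\cB$, compatibly with $\Ind$, and they fix $\sigma_v$. The classes $f_p$ are algebraic, and we let $F_p\in\cB$ be semistable of class $f_p$ and phase $1$. The object $\Res F_p$ has rank $2$, so it is stable. Hence the $F_p$ are sixteen distinct simple objects of the heart.

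We deform $\sigma_v$ using the $\Gamma$-invariant central charges
\[
Z_s(\Ind a+te)=(st-\rk a)+i\deg a,\qquad0\leq s<\tfrac83 .
\]
They correspond to positive planes because $s^2<8$. Note that $Z_s(f_p)$ tends to $0$ as $s$ tends to $\frac83$.

\begin{Lem}
These central charges lift to a path $\tau_s$ of $\Gamma$-invariant stability conditions, all with the same heart as $\sigma_v$.
\end{Lem}

\begin{proof}
By Bridgeland's covering theorem \cite{Bri}, it is enough to exclude an algebraic class $u$ with $u^2=-2$ and $Z_s(u)=0$ for some $0<s<\frac83$. The invariance then follows from the uniqueness of lifts, and the heart is constant because $\operatorname{Im}Z_s$ is.

For such a class, $\bar u\neq0$ because $Z_0(u)\neq0$. So $\bar u^2<0$, that is, $\nu(u)<2$. By \eqref{eq:inv} we have $\nu(u)\neq0$. Write $\bar u=\frac12\Ind b+t'e$, with $b=\Res u$ and $t'\in\mathbb Q$. Then $\deg b=0$, $\rk b=2st'$ and
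\[
b^2=16t'^2-\epsilon\leq\tfrac12(\rk b)^2<\tfrac{128}9t'^2,\qquad\epsilon\in\{1,\tfrac14\},
\]
by Lemma \ref{lem:nu}. Hence $-\epsilon\leq b^2<8\epsilon$. As $b^2$ is even and $t'$ is rational, we get $b^2=0$. If $\epsilon=\frac14$, then $0<|\rk b|<\frac23$, which is absurd. If $\epsilon=1$, then $|\rk b|=1$, and we excluded such a class after Lemma \ref{lem:caseA}.
\end{proof}

\subsection{The wall-crossing argument}

\begin{proof}[Proof of Theorem A for $d=1$]
Let $E$ be a base point, and set $I=\Ind(jE)$ for a very general $j\in J$. Since $jE\not\cong\iota(jE)$, the object $I$ is $\tau_0$-stable. By \eqref{eq:theta} we have $\Hom(I,F_p)=\Hom(jE,\Res F_p)\neq0$ for all $p$. So a very general map $I\to\bigoplus_pF_p$ is surjective. Its kernel $K$ has class $\Ind(v-8w)-6e$.

Both $I$ and $K$ are very general members of irreducible families that are preserved by $\Gamma$. So the classes of their $\tau_s$-stable factors, counted with multiplicity, can be grouped into $\Gamma$-orbits. We call the sum $\Ind a+te$ over one orbit a \emph{block}. The numbers $\deg a$ are positive and add up to $6$. Each factor contributes at least $\frac12$ to $\deg a$, so no orbit has $16$ elements. By Lemma \ref{lem:nu} and \eqref{eq:inv}, each block is of one of two types.
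\begin{itemize}
\item[(I)] We have $a^2\geq4t^2$.
\item[(II)] The orbit consists of four spherical classes. Then $a=2b$ with $b^2=t^2-1$, so that $t$ is odd and $\deg a$ is even.
\end{itemize}
There is always a block of type (I). Indeed, Mukai's two-form is nonzero on the orbit $J\cdot E$, so the factors cannot all be rigid.

Consider a block of type (I) with $|\rk a|\leq\frac83|t|$. From $4t^2\leq\frac12(\rk a)^2+\frac16(\deg a)^2$, and from \eqref{eq:ample} when $t=0$, we obtain
\begin{equation}\label{eq:block}
|t|\leq3,\qquad\deg a\geq4,\qquad\deg a\geq5\ \text{ if }|t|\geq2 .
\end{equation}

We claim that $I$ is $\tau_s$-stable for all $s<\frac83$. Otherwise, take the first $s$ for which it is strictly semistable. All blocks have $\rk a=st$, so \eqref{eq:block} applies. If there is a single block, then $a=v$ and $t=0$. In this case all factors have phase $\frac12$ also at $s=0$, which is impossible. So there are a block of type (I) with $\deg a=4$ and $|t|\leq1$, and a block of type (II) with $\deg b=1$. Their coefficients $t$ are opposite, so $|t|=1$ and $b^2=0$. But then $a^2=(v-2b)^2=2$, which contradicts $a^2\geq4t^2$. This proves the claim.

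Now let $s$ be close to $\frac83$. By the claim, the factors of $K$ have phases less than $\frac12$. So each block satisfies
\[
0<st-\rk a\leq\operatorname{Re}Z_s(K)=16-6s .
\]
Together with $4t^2-4\leq a^2\leq\frac12(\rk a)^2+6$, this bounds $t$ independently of $s$. Hence, for $s$ close enough to $\frac83$, every block has $3\rk a=8t$ and $t<0$. The coefficients $t$ are then negative multiples of $3$ with sum $-6$. By \eqref{eq:block}, there is a block of type (I) with $t=-3$ and $\deg a\geq5$. The remaining block has $t=-3$ and $\deg a=1$, so it is of neither type. This contradiction completes the proof.
\end{proof}

\section{Further directions}\label{sec:further}

Our proof uses ampleness through \eqref{eq:ample}. So it does not cover line bundles that are only big and nef, such as the two studied in \cite{ABGR}, although it covers all their ample deformations. We expect Theorem A to hold for every nef line bundle on a fourfold of Kummer type.

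We have not addressed very ampleness of $H$ itself. Here there must be exceptions: if $H$ restricts to a polarization of type $(1,3)$ on the fibers of a Lagrangian fibration, then it does not embed them. It would be interesting to know whether there are others.

Finally, the bound $\deg g\leq3$ for fourfolds matches the dimension of $J$ in Lemma \ref{lem:maps}. For sixfolds one would need to treat classes of degree $4$, and therefore to move $G$ in a family larger than an orbit of $J$.

\appendix

\section{Noncommutative abelian surfaces}\label{sec:app}

We prove Proposition \ref{prop:nc}. The idea of deforming the derived category of a Kummer surface together with its involution is that of Bayer, Perry, Pertusi and Zhao, as described in \cite[Example 3.20]{Pert}. For equivariant categories and their moduli spaces we refer to \cite{BO,Ela}.

\subsection{The lattice}\label{app:lattice}

Let $\gamma$ be the involution of the Mukai lattice $\tL$ of a Kummer surface which changes the linearizations. Every $u\in\tL$ can be written as $\frac12\Ind(\Res u)+\varepsilon$ with $\varepsilon$ anti-invariant, and then
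\begin{equation}\label{eq:res}
(\Res u)^2=2u^2+2|\varepsilon|^2 .
\end{equation}
We need three facts.

First, $|\varepsilon|^2$ is an integer, and it is at least $2$ if $\varepsilon\neq0$. This follows from Lemma \ref{lem:nu} if $\nu(u)\neq0$, and from the description of $\tL^\Gamma$ otherwise.

Second, there is no anti-invariant class of square $-2$. Indeed, the stability conditions induced from an abelian surface lie in $\Stab^\dagger$ \cite{BO}, and their central charges vanish on anti-invariant classes.

Third, every $x\in\Lambda$ is of the form $\Res u$, with $u^2\geq-2$ if $x^2\geq0$. This is clear for $x\in2\Lambda$. Otherwise $x$ is congruent modulo $2$ to a primitive $x_0$ with $x_0^2\in\{0,2\}$. On an abelian surface where $x_0$ is algebraic, the stable objects of class $x_0$ form a torus on which $-1$ has a fixed point. This gives a lift $u_0$ with $u_0^2\geq-2$, and we take $u=u_0+\Ind\frac{x-x_0}2$. In particular, $\Res$ is surjective, and $\Ind\Lambda$ is the whole invariant lattice.

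\subsection{The family of categories}

Choose $v,w\in\Lambda$ and an isometry $H^2(X,\ZZ)\cong v^\perp$ that sends $H$ to $\pm w$. Up to isomorphisms of $(\tL,\gamma)$ there are finitely many choices, since $\tL$ is an overlattice of a fixed lattice. Each choice gives Hodge structures on $\Lambda$ and $\tL$, in which $v$ and the anti-invariant classes are algebraic.

The orthogonal complement of $\Ind\{v,w\}^\perp$ has signature $(2,16)$, and its discriminant group has at most six generators. So it splits as $U\oplus P$. By the surjectivity of the period map, $\tL$ is the Mukai lattice of a K3 surface. The lattice $P$ contains an ample class, since its complement has no class of square $-2$. Let $\mathcal S\to B$ be a versal algebraic family of $P$-polarized K3 surfaces, with this surface over $0\in B$. Near $0$, the base $B$ is identified with the deformation space of $(X,H)$. Set $\cB_b=D^b(\mathcal S_b)$ and $\cB=\cB_0$.

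By \eqref{eq:res} and the first two facts, no algebraic class of square $-2$ is orthogonal to a positive plane in $\Ind\La\otimes\RR$. So these planes lift to $\Stab^\dagger(\cB)$ \cite{Bri}. We choose the lift of the plane spanned by $v,w$ by deforming a relative stability condition from the large volume limit. After shrinking $B$, it is thus part of a stability condition $(\sigma_b)$ over $B$ \cite{BLMNPS}.

By \cite[Proposition 1.4]{Huy}, a symplectic Hodge isometry that fixes the central charge of an element of $\Stab^\dagger$ lifts to a unique autoequivalence fixing that element. Hence $\gamma$ lifts to an involution of $\cB$ that fixes $\sigma_0$. Since $\gamma$ remains a Hodge isometry along $B$, its kernel $\sG$ deforms over an \'etale neighborhood of $0$, as in \cite[\S6]{LO}. It remains an involution because $\sO_\Delta$ is rigid. It also fixes $\sigma_b$ for $b$ near $0$. To see this, perturb $\sigma_b$ and $\gamma\sigma_b$ in the same way, so that they become generic for the class of a point. They have the same stable objects of this class for $b=0$, hence for nearby $b$ by openness and properness. These objects and the central charge determine a stability condition \cite[\S10]{Bri}.

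We carry out this construction for each of the finitely many choices. By \cite{MP}, there are arbitrarily small deformations $(X',H')$ of $(X,H)$ that are birational to some $\Kum_n(A)$. By \cite{Yos16}, such an $X'$ is an Albanese fiber of a moduli space on $A$, for the plane spanned by its Mukai vector and the class of $H'$. By parallel transport this singles out one of our choices, and a point $b_1\in B$. There is an equivalence $\cB_{b_1}\cong D^b(\Kum_1(A))$ which matches the lattices and, by \cite{Bri}, the stability conditions. By the uniqueness in \cite{Huy}, it matches the involutions.

The obstruction in $H^3(\ZZ/2,\CC^*)$ for $\gamma$ to define a group action is constant on $B$, and it vanishes at $b_1$. So, after an \'etale base change, we get a family of equivariant categories $\cA_b$, with $\cA_{b_1}\cong D^b(A)$ by \cite{Ela}. We set $\cA=\cA_0$. The class of an object $G$ is defined by $\Ind[G]=[\Ind G]$.

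The lifts of all positive planes are fixed by $\gamma$, so they induce stability conditions on $\cA$. If $G$ is stable, then either $\Ind G$ is stable or $G=\Res G'$ with $G'$ stable. In both cases $[G]^2\geq0$, by \eqref{eq:res} and the first fact. Conversely, the third fact and the existence of semistable objects on K3 surfaces \cite{BM} give semistable objects in $\cA$ of every nonzero class with $x^2\geq0$.

\subsection{Moduli spaces}\label{app:moduli}

The obstruction to deforming a stable object $G$ lies in $\Ext^2(G,G)\cong\CC$. It is detected by its trace on $\Ind G$, which is the obstruction to deforming $\det\Ind G$. So moduli spaces of stable objects are smooth, and they are smooth over $B$ for the classes $v,w$. They are symplectic by Serre duality. They are proper when there are no strictly semistable objects, because semistable reduction \cite{BLMNPS} can be done equivariantly, by the uniqueness of Harder-Narasimhan filtrations; compare \cite{BO}.

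Let $x=v$, or let $x=w$ if $\sigma_0$ lies on no wall for $w$. After shrinking $B$, we get a smooth proper family $M_b(x)$. The determinant class of \cite{BM} is positive on all curves, and it is big because it is so at $b_1$. By the base point free theorem it is ample, as in \cite{BLMNPS}. So $M_0(x)$ is a projective deformation of a moduli space on $A$.

Yoshioka \cite{Yos01}, see also \cite{MYY2}, relates the latter to $\widehat A\times A^{[m]}$, with $2m=x^2$, by deformations of the surface and Fourier-Mukai transforms. These are compatible with $\iota$ and with Mukai's homomorphism. Hence the Albanese fibers of $M_b(v)$ form a family of $\Kum_n$ type through $X'$, with the same periods as the deformations of $(X,H)$. The global Torelli theorem for polarized varieties \cite{Mar11} gives (6).

For $m\geq2$, the fixed locus of $-1$ on $A^{[m]}$ has a K3 component. To see this, write $m-2$ as a sum of three triangular numbers. Let $W_0$ be the subscheme of that length defined by powers of the maximal ideals of three points of $A[2]$. It has no invariant deformations, so the subschemes $W_0\cup\{a,-a\}$ fill an open set of a component. By deformation we get a K3 component $S\subseteq M_b(x)$. As $S$ is simply connected, its objects can be linearized simultaneously. So $S$ is a moduli space of stable objects in $\cB_b$, and its universal family gives the equivalence in (5c) \cite{BM}.

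\subsection{Hochschild cohomology and the group $J$}

For a point $s\in S$, the complex $\RHom(\sO_s,\gamma\sO_s)$ is the normal space to $S$ in $M_b(x)$, placed in degree one. Hence
\begin{equation}\label{eq:HH}
\Ext^i(\sO_\Delta,\sG)=H^{i-1}(S,N_{S/M_b(x)}).
\end{equation}
The Euler characteristic of the left hand side is the trace $-8$ of $\gamma$. For $x=v$, the normal bundle is $\sO^{\oplus4}\oplus N$, where $N$ is the normal bundle in the Albanese fiber. So $\chi(N)=0$. At $b_1$ we have $\Ext^1(\sO_\Delta,\sG)=\HH^1(A)=\CC^4$, so $N$ has no sections there. The bundle $N$ is hyperholomorphic, so its sections are parallel and their number is constant along twistor lines. Any two marked deformations are joined by a chain of such lines \cite{Mar11}, and $\iota$ deforms along them. Hence $H^0(N)=0$ for all $b$. As $N$ is self-dual, it has no cohomology.

The Hochschild homology and cohomology of $\cA_b$ are the invariants of those of $\cB_b$, plus a twisted part given by the invariants of \eqref{eq:HH}; see \cite{Per}. The twisted part of $\HH_0$ comes from $i=2$, so it vanishes. Therefore $\iota$ acts trivially on $\HH_0(\cA_b)$. Consequently, any Euler characteristic or Chern character that is additive in $G$ is one half of its value on $G\oplus\iota G=\Res\Ind G$. So it is computed from the Mukai vector of $\Ind G$, by a formula that is locally constant on $B$. This proves (1) and completes (2). It also transports (5a) and the isometry in (5b) from $\widehat A\times A^{[m]}$, where they follow from the description of $H^2$ \cite{Yos01}.

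Next, $\HH^1(\cA_b)=H^0(S,N_{S/M_b(v)})$ has dimension $4$ for all $b$. The kernels of autoequivalences form a group algebraic space over $B$ with these Lie algebras. Its fibers are smooth of constant dimension, so its identity component $\mathcal J$ is smooth over $B$. By \eqref{eq:HH}, the Lie algebra of $\mathcal J_b$ acts faithfully on every moduli space that contains such a surface $S$. So $\mathcal J_b$ is isogenous to the abelian fourfold $\Aut^0(M_b(v))$. Thus $\mathcal J$ is an abelian scheme, with fiber $A\times\widehat A$ at $b_1$. This gives (3) for $J=\mathcal J_0$. The statements on the orbits in (5) follow from the Beauville-Bogomolov decomposition.

\subsection{The remaining statements}

A primitive isotropic class $T$ has no walls, so its moduli space is a nonempty smooth proper symplectic surface. The twisted universal family gives a fully faithful functor to $\cA$, by the usual criterion on point objects. It is an equivalence, because $\cA$ is indecomposable with Serre functor $[2]$. The surface is abelian because $\HH^1(\cA)\neq0$. This proves (4), and the argument applies to every $\cA_b$.

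For (7), take an isotropic $f\in w^\perp\subseteq\Lambda$ and $y\in2\Lambda$ orthogonal to $f,w$, with $y^2\pr{T,f}\neq0$. The image of $T$ under the Eichler transvection,
\[
T'=T+\pr{T,f}y-\pr{T,y}f-\tfrac12y^2\pr{T,f}f,
\]
is isotropic and congruent to $T$ modulo $2$, and $\pr{T',w}=1$. As we scale $y$, its direction tends to that of $f$. We can choose $f$ close to a real isotropic class of type $(1,1)$. Then $T'$ is algebraic at some $b$ close to $0$. By (4) we have $\cA_b\cong D^b(A)$, with $T'=-[\sO_0]$ and $w=(1,0,-d)$. The involution $\iota$ inverts $\mathcal J_b$, so it is conjugate to $(-1)^*$. This proves (7).

It remains to prove (5) for an arbitrary rational plane $\Pi\ni x$ on no wall for $x$. We repeat the construction of the family $\cA_b$, keeping $\Pi$ algebraic instead of $v,w$. The central fiber is again $\cA$, by the uniqueness in \cite{Huy}. By semicontinuity and the constancy of the Euler characteristic, the groups $\Ext^i(\sO_\Delta,\sG)$ keep their dimensions near $0$. So (1) and (4) hold there. The same transvections, with $x$ in place of $w$, give a nearby fiber of the form $D^b(A)$. The arguments from Section \ref{app:moduli} onwards now apply to this family. \qed

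\end{document}
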